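\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,theorem}

\let\eps=\varepsilon \let\kappa=\varkappa
\newcommand\norm[1]{\left\|#1\right\|}
\newcommand\qed{\ifhmode\unskip\nobreak\fi\quad
   \ifmmode\square\else\hbox{$\square$}\fi}
\newcommand\proofskip{\vspace{\theorempostskipamount}}
\newcommand\proof[1]{\noindent\textit{Proof#1}}
\newcommand\Ex{\mathbb E}
\newcommand\Cr{\mathcal C}
\newcommand\gmin{\underline\gamma}
\newcommand\gmax{\overline\gamma}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
{\theorembodyfont{\normalfont}\newtheorem{rem}[theorem]{Remark}
                        \newtheorem{defn}[theorem]{Definition}
                        \newtheorem{exm}[theorem]{Example}}

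\begin{document}

\begin{center}
\Large\bf T-ENTROPY AND ULAM'S CONJECTURE FOR HYPERBOLIC AND COLLET--ECKMANN MAPS
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\renewcommand\abstractname{}
\begin{abstract}
In 1960 Ulam conjectured that the invariant density of a map is the $L^1$ limit of the stationary
vectors of the finite Markov chains obtained by partitioning its phase space. The known proofs need
expansion at each step, convex branches, or partitions adapted to the dynamics. We prove the
conjecture for two classes of maps without these properties. The first consists of the
exponentially mixing maps with a positive H\"older invariant density, in \emph{any} dimension and
for \emph{arbitrary} regular partitions. The second consists of the Collet--Eckmann maps of an
interval with nondegenerate critical points, uniformly positive Lyapunov exponents and a unique
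invariant density; here the error is optimal up to a logarithm. In particular, the conjecture holds
for \emph{almost every} logistic map. The starting point is that the information lost in one step of
Ulam's scheme is a $t$-entropy.
\end{abstract}

\bigbreak\bigskip

\quad\parbox{13cm}{\textbf{Keywords:} {\itshape Ulam's method, transfer operator, t-entropy,
variational principle, invariant density, Collet--Eckmann condition}

\medbreak \textbf{2020 MSC:} 37M25; 37C30; 37E05}

\vspace{5mm} \tableofcontents

\section{Introduction}\label{1..}

The subject of this article is the approximation of invariant densities by finite Markov chains.

Let $(X,m)$ be a probability space and $T\!:X\to X$ a measurable map under which preimages of null
sets are null. Let $\xi$ be a finite partition of $X$ into sets of positive measure, called
\emph{cells}. Three operators in $L^1(X,m)$ are attached to these data:

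a) the \emph{Perron--Frobenius} operator $P$, defined by the identity
\begin{equation}\label{1,,1}
 \int Pg\cdot\psi\,dm=\int g\cdot\psi\circ T\,dm,\qquad \psi\in L^\infty(X,m);
\end{equation}

b) the \emph{averaging} operator $E$, which replaces a function on each cell by its mean value;

c) the \emph{Ulam} operator $Q=EP$.

By a \emph{density} we mean a nonnegative function with integral $1$. A density $f$ is
\emph{invariant} if $Pf=f$, and a density $f_\xi$ is an \emph{Ulam density} if $Qf_\xi=f_\xi$. To
find the latter is to find a stationary vector of the stochastic matrix
\begin{equation}\label{1,,2}
 \frac{m(I\cap T^{-1}I')}{m(I)},\qquad I,I'\in\xi .
\end{equation}
Ulam \cite[Chapter VI]{Ulam} proposed this scheme for an interval divided into $n$ equal parts. He
conjectured that if $T$ has an invariant density, then the functions $f_\xi$ converge in $L^1$ to
such a density as the cells shrink. The scheme has since become a standard way of computing
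invariant measures in every dimension. We recall what has been proved about it.

Li \cite{Li} confirmed the conjecture for piecewise $C^2$ maps of an interval with $\inf|T'|>2$.
His argument is that $E$ does not increase the variation of a function, while $P$ contracts it up to
an additive constant. For these maps the error is $O(n^{-1}\ln n)$, and in general this cannot be
improved \cite{Keller,BoseMurray}. Blank and Keller \cite{BlankKeller} treated piecewise expanding
maps with smaller slopes, and Keane, Murray and Young \cite{KMY} studied expanding maps of the
circle. Miller \cite{Miller} and Murray \cite{Murray} treated maps with convex branches, in the
second case with a neutral fixed point. In higher dimensions Ding and Zhou \cite{DingZhou} extended
Li's argument to piecewise expanding maps whose expansion is strong enough. Froyland
\cite{Froyland} obtained weak convergence for two-dimensional Anosov maps when $\xi$ is a Markov
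partition.

As far as we know, two basic cases have remained open. One is that of hyperbolic or weakly expanding
maps in dimension greater than one, with partitions that are not adapted to the map. The norms in
which $P$ has good spectral properties are then poorly compatible with $E$ (see \cite{BKL} for Anosov
maps). The other is that of smooth interval maps with \emph{critical points}, beginning with the
logistic family
\begin{equation}\label{1,,3}
 T_a(x)=ax(1-x),\qquad x\in[0,1],\quad 0<a\le4 .
\end{equation}
Here invariant densities are unbounded, and $P$ does not act on functions of bounded variation.

\begin{rem}\label{1..1}
Ulam's chain is a small random perturbation of $T$, and stochastic stability of maps with critical
points has been proved by Benedicks and Young \cite{BY}, Baladi and Viana \cite{BV}, and Shen
\cite{Shen}. These theorems concern additive noise or random smooth maps close to $T$. Ulam's
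transition probabilities jump at the boundaries of the cells, so they are not of this kind.
\end{rem}

In this article we treat both cases. Throughout, $\norm{\,\cdot\,}$ is the norm of $L^1(X,m)$. For an
exponentially mixing map with a positive $\alpha$-H\"older invariant density $f$, and cells of
diameter at most $h$, we prove (Theorem \ref{4..2}) that
\begin{equation}\label{1,,4}
 \norm{f_\xi-f}\le Ch^\alpha\ln(1/h).
\end{equation}
This covers all $C^2$ expanding maps and all transitive $C^2$ Anosov diffeomorphisms that have an
invariant density. For Collet--Eckmann maps and $n$ equal cells we prove (Theorem \ref{5..2}) that
\begin{equation}\label{1,,5}
 \norm{f_\xi-f}\le C\ln n\cdot\norm{f-Ef}=O(n^{-q})\quad\text{for every}\ \ q<1/2 .
\end{equation}
No step function is closer to $f$ than $\frac12\norm{f-Ef}$, and the exponent $1/2$ is sharp. It
follows that Ulam's conjecture is true for $T_4$ and for Lebesgue almost every map \eqref{1,,3}.

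The method originates in the work of Antonevich, Bakhtin and Lebedev \cite{ABL}. They express the
logarithm of the spectral radius of a weighted transfer operator as the maximum, over invariant
measures, of an integral of the weight's logarithm plus a quantity they call $t$-\emph{entropy}. We
apply the lower estimate in this variational principle to the measure $f_\xi\,dm$, which is
\emph{not} invariant. Its $t$-entropy turns out to be the information destroyed by the averaging $E$.
This gives a bound for $\norm{Pf_\xi-f_\xi}$ which involves no space of smooth functions, and
\eqref{1,,4} follows quickly. For maps with critical points this bound is void. There we use the
variational principle in its older form, without the entropy term, for a finite family of
truncations of $\ln|T'|$. It converts information on invariant measures into an estimate along all
paths of all Ulam chains.

Some hypothesis on $T$ is necessary, since an attracting orbit can absorb Ulam's chain (Example
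\ref{5..4}). We do not decide the conjecture for the null set of logistic maps that have an invariant
density but violate the Collet--Eckmann condition. Nor do we treat singular physical measures of
hyperbolic attractors.

The plan of the article is the following. Section~\ref{2..} lists elementary properties of Ulam
densities. Section~\ref{3..} introduces their $t$-entropy and estimates it, and Section~\ref{4..}
deduces \eqref{1,,4}. In Section~\ref{5..} we formulate the convergence theorem for maps with
critical points. Its proof rests on an expansion estimate for pseudo-orbits (Section~\ref{6..}) and
on a description of the iterates of $Q$ by random intervals (Section~\ref{7..}). It is completed in
Section~\ref{8..}.

\section{Ulam densities. Starting properties}\label{2..}

A \emph{step function} is a function constant on each cell. For a set $J$ of positive measure we
denote by $u_J=\mathbf 1_J/m(J)$ the uniform density on $J$. For a bounded function $\psi$ we denote
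by $\osc_\xi\psi$ the greatest of its essential oscillations on the cells. The operators $P$, $E$,
$Q$ are positive and preserve integrals, so they do not increase the norm.

\begin{prop}\label{2..1}
a) An Ulam density exists. If it is not unique, then there are two Ulam densities at distance\/ $2$.

b) For any Ulam density\/ $f_\xi$ and any bounded\/ $\psi$,
\begin{equation}\label{2,,1}
 \left|\int(Pf_\xi-f_\xi)\,\psi\,dm\right|\le\frac12\osc_\xi\psi\cdot\norm{Pf_\xi-f_\xi}.
\end{equation}

c) For any\/ $f\in L^1$ and any step function\/ $g$ we have\/ $\norm{f-Ef}\le2\norm{f-g}$.
\end{prop}

\proof. a) A finite stochastic matrix has a stationary vector, and if it has several, then it has two
with disjoint supports.

b) The function $Pf_\xi-f_\xi$ has zero integral over each cell. So we may subtract from $\psi$, on
each cell, the midpoint of its essential range.

c) This follows from $f-Ef=(f-g)-E(f-g)$. \qed

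\section[$\boldsymbol t$-entropy of an Ulam density and the lower estimate for the spectral
potential]{$\boldsymbol t$-entropy of an Ulam density and the\\ lower estimate for the spectral
potential}\label{3..}

We first recall the result of \cite{ABL}. Let $T$ be a continuous map of a compact space $X$. Let
$A$ be a \emph{transfer operator}, that is, a positive operator in $C(X)$ with
$A(\psi\circ T\cdot g)=\psi Ag$. Its \emph{spectral potential} $\lambda(\varphi)$ is the logarithm of
the spectral radius of $A_\varphi=A(e^\varphi\,\cdot\,)$. The $t$-\emph{entropy} of an invariant
probability measure $\mu$ is
\begin{equation}\label{3,,1}
 \tau(\mu)=\inf_{k,\,D}\frac1k\,\sup_\nu\sum_{g\in D}\mu(g)\ln\frac{\nu(A^kg)}{\mu(g)},
\end{equation}
where $D$ runs over finite continuous partitions of unity and $\nu$ over probability measures. By
\cite[Theorem 5.6]{ABL},
\begin{equation}\label{3,,2}
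 \lambda(\varphi)=\max_\mu\bigl(\mu(\varphi)+\tau(\mu)\bigr),\qquad
 \tau(\mu)=\inf_{\varphi\in C(X)}\bigl(\lambda(\varphi)-\mu(\varphi)\bigr),
\end{equation}
the maximum being taken over invariant probability measures.

To see what corresponds to \eqref{3,,1} in our setting, put $A=P$, $k=1$, $\mu=f_\xi\,dm$ and
$\nu=Pf_\xi\,dm$. Then $\nu(Pg)=\int g\cdot(Pf_\xi)\circ T\,dm$, and for infinitely fine $D$ the sum
formally becomes the following integral. This computation serves only to motivate the definition.

\begin{defn}\label{3..1}
The $t$-\emph{entropy of an Ulam density} is
$$
 \tau_1(f_\xi):=\int_{\{f_\xi>0\}}f_\xi\ln\frac{(Pf_\xi)\circ T}{f_\xi}\,dm .
$$
\end{defn}

\begin{prop}\label{3..2}
For any Ulam density,
\begin{equation}\label{3,,3}
 \tau_1(f_\xi)=\int Pf_\xi\,\ln\frac{Pf_\xi}{f_\xi}\,dm\ \ge\ \frac12\norm{Pf_\xi-f_\xi}^2 .
\end{equation}
\end{prop}

\proof. By \eqref{1,,1} we have $\tau_1(f_\xi)=\int Pf_\xi\ln Pf_\xi\,dm-\int f_\xi\ln f_\xi\,dm$. The
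functions $Pf_\xi$ and $f_\xi$ have the same integral over each cell. In particular, $Pf_\xi$
vanishes on the cells where $f_\xi$ does. On each of the other cells $\ln f_\xi$ is constant. Hence
$\int f_\xi\ln f_\xi\,dm=\int Pf_\xi\ln f_\xi\,dm$, which gives the equality. The inequality is
Pinsker's. \qed\proofskip

The next lemma is the counterpart of the estimate $\lambda(\varphi)\ge\mu(\varphi)+\tau(\mu)$. As in
\cite[Lemma 5.1]{ABL}, the proof uses only the concavity of the logarithm. The last term of
\eqref{3,,4} accounts for the lack of invariance.

\begin{lemma}\label{3..3}
Let\/ $\varphi$ and\/ $\ln g$ be bounded measurable functions, and let\/
$P(e^\varphi g)\le e^\lambda g$ for some\/ $\lambda\in\mathbb R$. Then every Ulam density satisfies
\begin{equation}\label{3,,4}
 \int\varphi f_\xi\,dm+\tau_1(f_\xi)\le\lambda+\int(Pf_\xi-f_\xi)\ln g\,dm .
\end{equation}
\end{lemma}

\proof. The function $f_\xi$ does not exceed a multiple of $e^\varphi g$. Therefore $Pf_\xi$ is
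bounded, and all the integrals below are finite. Jensen's inequality for the measure $f_\xi\,dm$
gives
\begin{align*}
 \int_{\{f_\xi>0\}}f_\xi\ln\left(\frac{e^\varphi g}{f_\xi}\cdot\frac{Pf_\xi}{g}\circ T\right)dm
 &\le\ln\int e^\varphi g\cdot\frac{Pf_\xi}{g}\circ T\,dm\\[3pt]
 &=\ln\int\frac{P(e^\varphi g)}{g}\,Pf_\xi\,dm\le\lambda .
\end{align*}
By \eqref{1,,1} the left-hand side equals
$\int\varphi f_\xi\,dm+\tau_1(f_\xi)-\int(Pf_\xi-f_\xi)\ln g\,dm$. \qed

\begin{theorem}\label{3..4}
{\bf [Almost invariance of Ulam densities]\,} Suppose that\/ $T$ has an invariant density\/ $f$
with bounded logarithm. Then for every finite partition\/ $\xi$ and every Ulam density,
\begin{equation}\label{3,,5}
 \norm{Pf_\xi-f_\xi}\le\osc_\xi\ln f .
\end{equation}
\end{theorem}

\proof. Take $\varphi=0$, $\lambda=0$ and $g=f$ in Lemma \ref{3..3}. Together with \eqref{3,,3} and
\eqref{2,,1} it yields
$$
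 \frac12\norm{Pf_\xi-f_\xi}^2\le\tau_1(f_\xi)\le\frac12\osc_\xi\ln f\cdot\norm{Pf_\xi-f_\xi}. \qed
$$

Lemma \ref{3..3} also restricts the limits of Ulam's scheme when no invariant density is available.

\begin{corol}\label{3..5}
Let\/ $T$ be a\/ $C^1$ local diffeomorphism of a closed Riemannian manifold, $m$ the normalized
volume, and\/ $A=P$. Let\/ $\mu$ be a weak limit of measures\/ $f_\xi\,dm$ along a sequence of
partitions whose cell diameters tend to zero. Then\/ $\mu$ is invariant and\/ $\tau(\mu)\ge0$. In
particular, if\/ $\lambda(0)=0$, then\/ $\mu$ attains the maximum in\/ \eqref{3,,2} for\/
$\varphi=0$.
\end{corol}

\proof. For continuous $\psi$ the integral in \eqref{2,,1} tends to zero, so $\mu$ is invariant. Take
$\varphi\in C(X)$ and $\lambda>\lambda(\varphi)$. The function
$g=\sum_{k\ge0}e^{-k\lambda}A_\varphi^k\mathbf 1$ is continuous, $g\ge1$, and
$A_\varphi g\le e^\lambda g$. Since $\tau_1(f_\xi)\ge0$, passing to the limit in \eqref{3,,4} gives
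$\mu(\varphi)\le\lambda$. It remains to use \eqref{3,,2}. \qed

\section{Ulam's conjecture for exponentially mixing maps}\label{4..}

In this section $X$ is a closed connected Riemannian manifold and $m$ is the normalized volume. We
write $\norm{\,\cdot\,}_\alpha$ for the H\"older norm with exponent $\alpha\in(0,1]$.

\begin{defn}\label{4..1}
Let $0<h\le1/2$ and $\varrho\ge1$. A partition is $(h,\varrho)$-\emph{regular} if each of its cells
$I$ has diameter at most $h$ and measure at least $h^\varrho$, and
$$
 m\{\,x\in I\mid\dist(x,X\setminus I)<r\,\}\le h^{-\varrho}r\qquad\text{for all}\ \ r>0.
$$
\end{defn}

Fine cubic grids on a torus and fine quasi-uniform triangulations are regular with a fixed
$\varrho$. No relation between the partition and the map is required.

\begin{theorem}\label{4..2}
{\bf [Convergence for exponentially mixing maps]\,} Let\/ $T$ have a positive\/ $\alpha$-H\"older
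invariant density\/ $f$. Suppose that for some\/ $\theta\in(0,1)$ the measure\/ $\mu=f\,dm$
satisfies
\begin{equation}\label{4,,1}
 \bigl|\mu(\psi\cdot\psi'\circ T^k)-\mu(\psi)\mu(\psi')\bigr|\le
 \mathrm{const}\cdot\theta^k\norm{\psi}_\alpha\norm{\psi'}_\alpha
\end{equation}
for all\/ $k\ge0$ and all\/ $\alpha$-H\"older functions\/ $\psi,\psi'$. Then for each\/ $\varrho$ there
is a constant\/ $C$ such that every Ulam density of every\/ $(h,\varrho)$-regular partition satisfies
$$
 \norm{f_\xi-f}\le Ch^\alpha\ln(1/h).
$$
For small\/ $h$ the Ulam density is unique.
\end{theorem}

\proof. The letter $C$ denotes constants independent of $\xi$, $h$ and $k$. Given a cell $I$ and
$r\in(0,1]$, put $\psi_I(x)=\min\{1,\dist(x,X\setminus I)/r\}$. Then $0\le\psi_I\le\mathbf 1_I$ and
$\norm{\mathbf 1_I-\psi_I}\le h^{-\varrho}r$. The H\"older norms of $\psi_I$ and $\psi_I/f$ are at
most $C/r$. In the equality
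$$
 m(I\cap T^{-k}I')=\mu\bigl((\mathbf 1_I/f)\cdot\mathbf 1_{I'}\circ T^k\bigr)
$$
replace the two indicators by $\psi_I$ and $\psi_{I'}$. As $\mu$ is invariant and $\ln f$ is bounded,
the error is at most $Ch^{-\varrho}r$. Now \eqref{4,,1} gives
$$
 \bigl|m(I\cap T^{-k}I')-m(I)\mu(I')\bigr|\le C\bigl(h^{-\varrho}r+\theta^kr^{-2}\bigr).
$$
Take $r=\theta^{k/3}$, divide by $m(I)$, and sum over the cells $I'$, of which there are at most
$h^{-\varrho}$. We obtain $\norm{EP^ku_I-Ef}\le Ch^{-3\varrho}\theta^{k/3}$. Choose
$k\le C\ln(1/h)$ for which the right-hand side is at most $h$. Since $f_\xi$ is a convex combination
of the $u_I$, we get $\norm{EP^kf_\xi-Ef}\le h$.

On the other hand, $Ef_\xi=f_\xi$, and so Theorem \ref{3..4} implies
$$
 \norm{f_\xi-EP^kf_\xi}\le\norm{f_\xi-P^kf_\xi}\le k\osc_\xi\ln f\le Ckh^\alpha .
$$
Adding these two estimates and $\norm{Ef-f}\le Ch^\alpha$, we get the first assertion. The second
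follows from it by Proposition \ref{2..1}\,a). \qed

\begin{corol}\label{4..3}
The conclusion of Theorem \ref{4..2} holds, with some\/ $\alpha>0$, for every\/ $C^2$ expanding map
of\/ $X$, and for every transitive\/ $C^2$ Anosov diffeomorphism of\/ $X$ that has an invariant
density.
\end{corol}

\proof. A $C^2$ expanding map has a positive H\"older invariant density satisfying \eqref{4,,1}
\cite[Chapter 2]{Baladi}. If a transitive $C^2$ Anosov diffeomorphism has an invariant density, then
this density is positive and H\"older \cite[Theorem 4.14]{Bowen}. The corresponding measure is a
Gibbs state and satisfies \eqref{4,,1} \cite[1.26 and Chapter 4]{Bowen}. \qed

\begin{rem}\label{4..4}
The last step of the proof of Theorem \ref{4..2} has an analogue in the theory of enhanced
dissipation \cite{FengIyer}. There too, a perturbed evolution which dissipates little is compared
with the unperturbed one over a mixing time. The dissipated quantity there is the $L^2$ norm, and the
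noise preserves the invariant measure. Ulam's noise in general does not.
\end{rem}

\section[Maps with critical points. Formulation of the convergence theorem]{Maps with critical
points.\\ Formulation of the convergence theorem}\label{5..}

From now on $X=[0,1]$, $m$ is Lebesgue measure, and the cells are $n$ equal intervals of length
$h=1/n$. We write $E_n$, $Q_n$, $f_n$ for $E$, $Q$, $f_\xi$, and $|J|$ for $m(J)$. The map
$T\!:[0,1]\to[0,1]$ is of class $C^2$. Its critical set $\Cr=\{T'=0\}$ is a nonempty finite subset of
$(0,1)$, and $T''\ne0$ on $\Cr$.

\begin{defn}\label{5..1}
We call such a map \emph{admissible} if there are $b,\chi>0$ for which

a) the \emph{Collet--Eckmann condition} holds:
\begin{equation}\label{5,,1}
 \bigl|(T^{i-1})'(Tc)\bigr|\ge be^{\chi i},\qquad c\in\Cr,\ \ i\ge1;
\end{equation}

b) every $T$-invariant probability measure $\mu$ satisfies
\begin{equation}\label{5,,2}
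 \int\ln|T'|\,d\mu\ge\chi .
\end{equation}
\end{defn}

We make no assumption on the recurrence of the critical orbits, on the Schwarzian derivative, or on
mixing.

\begin{theorem}\label{5..2}
{\bf [Convergence for Collet--Eckmann maps]\,} Let\/ $T$ be admissible.

a) Every sequence of Ulam densities\/ $f_n$ is relatively compact in\/ $L^1$, and its limit points
are invariant densities.

b) Suppose that\/ $T$ has only one invariant density\/ $f$. Then for all large\/ $n$ the Ulam density
is unique and
\begin{equation}\label{5,,3}
 \frac12\norm{f-E_nf}\le\norm{f_n-f}\le C\ln n\cdot\norm{f-E_nf}.
\end{equation}
Moreover, $\norm{f-E_nf}=O(n^{-q})$ for every\/ $q<1/2$.
\end{theorem}

The proof occupies Sections \ref{6..}--\ref{8..}. Before it we give the main application.

\begin{corol}\label{5..3}
{\bf [Ulam's conjecture for the logistic family]\,} The conclusions of Theorem \ref{5..2}\,b) hold
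for every map\/ \eqref{1,,3} satisfying the Collet--Eckmann condition. For Lebesgue almost every\/
$a\in(0,4]$, either\/ $T_a$ has no invariant density, or it has exactly one, $f$, and\/
$\norm{f_n-f}=O(n^{-q})$ for every\/ $q<1/2$.
\end{corol}

\proof. We use three known facts. First, for an $S$-unimodal Collet--Eckmann map the Lyapunov
exponents of periodic orbits have a positive lower bound \cite{NowickiSands}, and this bound holds for
all invariant measures \cite[Proposition 3.1]{BruinKeller}. So such a map $T_a$ is admissible.
Second, an $S$-unimodal map without a periodic attractor is ergodic with respect to Lebesgue measure
\cite{BlokhLyubich}, and hence has at most one invariant density. Third, almost every $T_a$ either
satisfies the Collet--Eckmann condition or has a hyperbolic attracting cycle \cite{AvilaMoreira}. In
the latter case the cycle attracts almost every point, and there is no invariant density.
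\qed\proofskip

For $a=4$ we have $f(x)=\pi^{-1}(x(1-x))^{-1/2}$, and $\norm{f-E_nf}$ is of exact order $n^{-1/2}$.
So in this case the error of Ulam's method lies between $C^{-1}n^{-1/2}$ and $Cn^{-1/2}\ln n$.

The following elementary example shows that \eqref{5,,2} cannot be omitted.

\begin{exm}\label{5..4}
Let $0<y<z<1$ with $y$ irrational. Let $T$ be a smooth map equal to $y+4(x-y)(z-x)/(z-y)$ on
$[y,z]$, with no critical points outside $[y,z]$, and with $T(x)<x$ on $(0,y)$. It satisfies
\eqref{5,,1}. All points outside $[y,z]$ tend to $0$, and there is exactly one invariant density,
which is positive on $(y,z)$. The cells visited by almost any orbit form a path of the chain
\eqref{1,,2}. Hence every cell inside $[y,z]$ leads to the cell containing $y$, and every other cell,
including that one, leads to $[0,1/n]$. The last cell is absorbing if $n>1/y$. Thus
$f_n=u_{[0,1/n]}$ and $\norm{f_n-f}=2$.
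\end{exm}

\section{Expansion along pseudo-orbits}\label{6..}

Let $T$ be admissible. Put $L=\max\{2,\max|T'|\}$ and $M=\max\{1,\max|T''|\}$. Since the critical
points are nondegenerate, the ratio $|T'(x)|/\dist(x,\Cr)$ is bounded away from zero and infinity.
Note also that $b<1$, by \eqref{5,,1} with $i=1$.

A \emph{pseudo-orbit} is a sequence $x_0,x_1,\dots$ in $[0,1]$ with $|x_{i+1}-Tx_i|\le h$. A finite
pseudo-orbit can always be continued. Ulam's scheme never makes an interval shorter than $h$, so it
does not see the contraction at distances less than $\sqrt h$ from $\Cr$. Accordingly we replace
$|T'|$ by the weight
$$
 \gamma(x):=\max\bigl\{|T'(x)|,\sqrt h\,\bigr\}.
$$
It is bounded by $L$ and is Lipschitz with constant $M$. The goal of this section is

\begin{theorem}\label{6..1}
There exist\/ $c_0,\sigma,h_0>0$ such that for all\/ $h\le h_0$, all pseudo-orbits and all\/
$k\ge1$,
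\begin{equation}\label{6,,1}
 \prod_{i=0}^{k-1}\gamma(x_i)\ge c_0\,e^{\sigma k}\min_{0\le i<k}\gamma(x_i).
\end{equation}
\end{theorem}

We begin with a truncated weight, to which the variational principle applies.

\begin{lemma}\label{6..2}
For each\/ $\delta\in(0,1)$ there exist\/ $C(\delta),h(\delta)>0$ such that for\/ $h\le h(\delta)$,
all pseudo-orbits and all\/ $k$,
$$
 \sum_{i=0}^{k-1}\ln\max\{\gamma(x_i),\delta\}\ge\frac{\chi k}{2}-C(\delta).
$$
\end{lemma}

\proof. The function $\varphi=\ln\max\{|T'|,\delta\}$ is continuous. By \eqref{5,,2},
$\mu(\varphi)\ge\chi$ for all invariant $\mu$. The variational principle for the spectral radius of
the weighted shift $\psi\mapsto e^{-\varphi}\,\psi\circ T$ in $C[0,1]$ (see \cite[Section 1]{ABL} and
the references there) reads
$$
 \lim_{N\to\infty}\frac1N\min_x\sum_{i=0}^{N-1}\varphi(T^ix)=\min_\mu\mu(\varphi).
$$
So for some $N$ all these sums exceed $3\chi N/4$. By uniform continuity, if $h$ is small, then the
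sum of $\varphi$ over any $N$ consecutive points of a pseudo-orbit exceeds $\chi N/2$. Splitting
$0,\dots,k-1$ into groups of length $N$ and a remainder, we get the assertion with
$C(\delta)=N(\chi/2-\ln\delta)$. \qed\proofskip

Next we show that the loss at a close approach to $\Cr$ is recovered. This is a version of the
binding argument of Benedicks and Carleson \cite{BC}. As in \cite{Shen}, distortion is controlled by
the growth of the derivatives along the critical orbit, and not by its slow recurrence.

\begin{lemma}\label{6..3}
There exists\/ $\delta_1\in(0,1)$, independent of\/ $h$, with the following property. If a
pseudo-orbit has\/ $r:=\gamma(x_0)<\delta_1$, then there is an integer\/ $p\ge\ln(1/r)/\ln L$ such
that
\begin{equation}\label{6,,2}
 \prod_{t=0}^{p-1}\gamma(x_t)\ge e^{\chi p/4},\qquad
 \prod_{t=1}^{i-1}\gamma(x_t)\ge\frac b2\,e^{\chi i}\quad\text{for}\ \ 1\le i\le p .
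\end{equation}
\end{lemma}

\proof. Let $c$ be the critical point nearest to $x_0$. For $i\ge1$ put
$$
 D_i=\bigl|(T^{i-1})'(Tc)\bigr|,\qquad d_i=|x_i-T^ic|,\qquad
 \eps_i=\frac{Md_i}{|T'(T^ic)|}=\frac{Md_iD_i}{D_{i+1}} .
$$
Let $p$ be the least $i\ge1$ with $rD_i\ge2e^{\chi i/4}$. It exists by \eqref{5,,1}, and $rL^p\ge1$
because $D_p\le L^p$.

Since $|T'(x_0)|\le r$ and $h\le r^2$, we have $d_1\le B_0r^2$, where $B_0$ depends only on $T$.
Further, $d_{i+1}\le|T'(T^ic)|\,d_i+Md_i^2+r^2$, that is,
$$
 \frac{d_{i+1}}{D_{i+1}}\le(1+\eps_i)\frac{d_i}{D_i}+\frac{r^2}{D_{i+1}} .
$$
Put $B=2\bigl(B_0+b^{-1}\sum_{t\ge1}e^{-\chi t}\bigr)$. If $\sum_{t<i}\eps_t\le1/2$, then this
recursion gives $d_t\le Br^2D_t$ for all $t\le i$. If in addition $i<p$, it follows that
$$
 \sum_{t\le i}\eps_t\le MB\sum_{t\le i}\frac{(rD_t)^2}{D_{t+1}}
 \le\frac{MB}{b}\sum_{t\ge1}e^{-\chi t}\min\bigl\{4e^{\chi t/2},\,r^2L^{2t}\bigr\}.
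$$
By dominated convergence the last expression tends to zero with $r$. Choose $\delta_1$ so that it is
at most $1/2$ for $r<\delta_1$. Then induction on $i$ gives $\sum_{t<p}\eps_t\le1/2$.

Finally, $\gamma(x_t)\ge|T'(x_t)|\ge(1-\eps_t)|T'(T^tc)|$. Therefore
$\prod_{t=1}^{i-1}\gamma(x_t)\ge D_i/2$ for $i\le p$, and both inequalities \eqref{6,,2} follow.
\qed\proofskip

The two lemmas cannot be used with the same threshold $\delta$, since the gain in the second need not
cover the constant $C(\delta)$ in the first. We use two thresholds, chosen so that the points lying
between them contribute little.

\medskip

\proof{ of Theorem \ref{6..1}.} Starting from the number $\delta_1$ of Lemma \ref{6..3}, choose
$\delta_1>\delta_2>\cdots$ such that
\begin{equation}\label{6,,3}
 \frac\chi8\cdot\frac{\ln(1/\delta_{l+1})}{\ln L}\ge C(\delta_l).
\end{equation}
Put $S=\ln\bigl(2L/(b\delta_1)\bigr)$, \ $l_0=\lceil16S/\chi\rceil$, and
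$h_0=\min_{l\le l_0}h(\delta_l)$.

For $\delta\le\delta_1$ we define the $\delta$-\emph{decomposition} of the set $\{0,\dots,k-1\}$. Scan
it from left to right. At each index $i$ which is not in an earlier block and has
$\gamma(x_i)<\delta$, start a \emph{block} $\{i,\dots,i+p-1\}$, where $p$ is given by Lemma
\ref{6..3} for the pseudo-orbit $x_i,x_{i+1},\dots$. The last block may be cut short at $k-1$. We then
call it \emph{unfinished}; all the other blocks are \emph{complete}. The indices outside the blocks
are \emph{free}.

Consider first the $\delta_1$-decomposition. Let $i_0$ be the first index of its unfinished block, if
there is one. By \eqref{6,,2},
$$
 \sum_{i\ne i_0}\ln\gamma(x_i)\ge k\ln\delta_1+\ln(b/2).
$$
Each summand is at most $\ln L$. So the absolute values of the negative summands add up to at most
$Sk$. Denote by $\Delta_l$ the sum of $\ln(1/\gamma(x_i))$ over all $i<k$ with
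$\delta_{l+1}\le\gamma(x_i)<\delta_l$. Allowing for the index $i_0$, we get
$\sum_{l\le l_0}\Delta_l\le Sk+\ln(1/\delta_{l_0+1})$. Hence there is an $l\le l_0$ with
\begin{equation}\label{6,,4}
 \Delta_l\le\frac{\chi k}{16}+\ln\frac1{\delta_{l_0+1}} .
\end{equation}

Now we estimate $\sum_{i<k}\ln\gamma(x_i)$ by means of the $\delta_{l+1}$-decomposition. Replacing
$\gamma$ by $\max\{\gamma,\delta_l\}$ at the free indices increases the sum by at most $\Delta_l$.
After this replacement:

a) a maximal run of $j$ free indices contributes at least $\chi j/2-C(\delta_l)$, by Lemma
\ref{6..2};

b) a complete block of length $p$ contributes at least $\chi p/4\ge\chi p/8+C(\delta_l)$, by
\eqref{6,,2} and \eqref{6,,3};

c) an unfinished block of length $j$ contributes at least
$\ln\min_{i<k}\gamma(x_i)+\ln(b/2)+\chi j$, by \eqref{6,,2}.

Every maximal free run, except possibly one starting at $0$, immediately follows a complete block.
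Since $\gamma\le L$, we obtain, whether or not there is an unfinished block,
$$
 \sum_{i<k}\ln\gamma(x_i)\ge\frac{\chi k}{8}-\Delta_l-C(\delta_l)+\ln\frac b{2L}
 +\ln\min_{i<k}\gamma(x_i).
$$
In view of \eqref{6,,4} this proves \eqref{6,,1} with $\sigma=\chi/16$. \qed

\section{Interval Statistic Theorem}\label{7..}

In this section we represent $Q_n^ku_J$ as the mean of uniform densities on random intervals, and
show that these intervals are rarely short. The statement is modelled on the growth lemmas for
billiards \cite{ChernovMarkarian}, and the use of level sets resembles the evolving sets of Morris
and Peres \cite{MorrisPeres}. All intervals below are closed and nondegenerate.

\begin{theorem}\label{7..1}
{\bf [Interval Statistic Theorem]\,} Let\/ $T$ be admissible and\/ $0<q<1/2$. There exist\/ $C_*$,
$n_0$ and\/ $\theta\in(0,1)$ with the following property. For any\/ $n\ge n_0$, any interval\/
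$J\subset[0,1]$ and any\/ $k\ge0$ there is a random interval\/ $J_k\subset[0,1]$ such that
\begin{equation}\label{7,,1}
 Q_n^ku_J=\Ex\,u_{J_k},\qquad \Ex\,|J_k|^{-q}\le C_*\bigl(1+\theta^k|J|^{-2q}\bigr).
\end{equation}
\end{theorem}

We first examine a single step. For an interval $K$ put
$$
 \gmin(K)=\min_K\gamma,\qquad \gmax(K)=\max_K\gamma,\qquad \beta(K)=|K|/\gmin(K).
$$
The Lipschitz property of $\gamma$ gives $\gmax(K)\le(1+M\beta(K))\,\gmin(K)$.

\begin{lemma}\label{7..2}
For any interval\/ $K$ there is a random interval\/ $J'$, taking finitely many values and contained
in the closed\/ $h$-neighborhood of\/ $T(K)$, such that
\begin{equation}\label{7,,2}
 Q_nu_K=\Ex\,u_{J'},\qquad \Ex\,\frac{\gmax(K)\,|K|}{|J'|}\le\bigl(1+M\beta(K)\bigr)^2 .
\end{equation}
\end{lemma}

\proof. Write the step density $g=Q_nu_K$ as $\int_0^\infty\mathbf 1_{\{g>t\}}\,dt$, and split each
set $\{g>t\}$ into maximal unions of consecutive cells. Give such a union $J'$ the probability
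$|J'|$ times the measure of the set of those $t$ for which it occurs. Then $g=\Ex\,u_{J'}$, and each
cell of $J'$ meets $T(K)$. The mean $\Ex\,|J'|^{-1}$ is the integral over $t$ of the number of these
unions. So it equals $\frac12\Var g$, where functions are extended by zero and the variation is taken
over $\mathbb R$. It suffices to prove that
\begin{equation}\label{7,,3}
 \Ex\,|J'|^{-1}\le\frac1{\gmin(K)|K|}+\frac M{\gmin(K)^2}=\frac{1+M\beta(K)}{\gmin(K)|K|}.
\end{equation}
If $\gmin(K)=\sqrt h$, this follows from $|J'|\ge h$. Otherwise $|T'|=\gamma$ on $K$, the map $T$ is
monotone on $K$, and
$$
 \Var Pu_K=\frac1{|K|}\Var\frac{\mathbf 1_K}{|T'|}
 \le\frac1{|K|}\left(\frac2{\gmin(K)}+\frac{M|K|}{\gmin(K)^2}\right).
$$
Since $E_n$ does not increase the variation \cite{Li}, we again get \eqref{7,,3}. \qed\proofskip

If $\beta(K)$ is large, the interval has to be cut first. Put $s=2q<1$. Fix $r_0>0$ less than one
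third of the least distance between two points of $\Cr\cup\{0,1\}$, and assume $\sqrt h\le r_0$. The
points whose distance from $\Cr$ has the form $2^i\sqrt h\le r_0$, \ $i=0,1,\dots$, divide $[0,1]$
into intervals which we call \emph{zones}.

\begin{lemma}\label{7..3}
There are constants\/ $C_1,C_2\ge1$, independent of\/ $h$, such that\/ $\beta(K)\le C_1$ for every
interval\/ $K$ inside a zone, and for every interval\/ $J$
\begin{equation}\label{7,,4}
 \sum_H\left(\frac{|J\cap H|}{|J|}\right)^{1-s}\le C_2,
\end{equation}
where the sum is over all zones\/ $H$.
\end{lemma}

\proof. There are three kinds of zones. A zone containing a critical point has length $2\sqrt h$. A
dyadic zone has length equal to its distance from $\Cr$. Each remaining zone is at distance at least
$r_0/2$ from $\Cr$. In all cases $|H|\le C_1\gmin(H)$, which gives the first assertion.

The number of zones of the first and third kinds is bounded, and at most two zones are covered by $J$
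only in part. Each of these contributes at most $1$ to \eqref{7,,4}. The dyadic zones contained in
$J$ and lying on a given side of a given critical point have lengths in geometric progression with
ratio $2$. Together they contribute at most $(1-2^{s-1})^{-1}$. \qed\proofskip

\proof{ of Theorem \ref{7..1}.} Let $\sigma$ be as in Theorem \ref{6..1}. Fix $\eta\in(0,1]$ with
$(1+M\eta)^2\le e^{s\sigma/4}$, and call an interval \emph{tame} if its $\beta$ is at most $\eta$.

We define a Markov chain $J_0=J,\,K_0,\,J_1,\,K_1,\dots$ as follows. If $J_i$ is tame, put $K_i=J_i$.
Otherwise let $K_i=J_i\cap H$ with probability $|J_i\cap H|/|J_i|$. Then obtain $J_{i+1}$ from $K_i$ by
Lemma \ref{7..2}. The conditional mean of $u_{K_i}$ given $J_i$ is $u_{J_i}$, so the equality in
\eqref{7,,1} holds. In both cases $\beta(K_i)\le C_1$.

Put $R_i=\gmax(K_i)|J_i|/|J_{i+1}|$ and $C_3=C_2(1+MC_1)^2$. Let $\kappa_i=e^{s\sigma/4}$ if $J_i$ is
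tame, and $\kappa_i=C_3$ otherwise. Inequalities \eqref{7,,4}, \eqref{7,,2} and Jensen's inequality
give
$$
 \Ex\bigl[(|J_i|/|K_i|)^s\bigm|J_i\bigr]\le C_2,\qquad \Ex\bigl[R_i^s\bigm|J_i\bigr]\le\kappa_i .
$$
Consequently the random variables
$$
 W_j=\prod_{i<j}\frac{R_i^s}{\kappa_i},\qquad W'_j=W_j\left(\frac{|J_j|}{|K_j|}\right)^s
$$
satisfy $\Ex\,W_j\le1$ and $\Ex\,W'_j\le C_2$. By the definition of $R_i$,
\begin{equation}\label{7,,5}
 |J_j|^{-s}=|J|^{-s}\,W_j\prod_{i<j}\kappa_i\,\gmax(K_i)^{-s}.
\end{equation}

Fix $k\ge1$ and an outcome of the chain. Since $K_{i+1}$ lies in the $h$-neighborhood of $T(K_i)$, we
can choose, going backwards from $i=k-1$, a pseudo-orbit with $x_i\in K_i$ for all $i<k$. We use it to
estimate the product in \eqref{7,,5} on the event
$$
 G_k=\bigl\{\,|J_i|<\ell\ \ \text{for all}\ \ 1\le i<k\,\bigr\},
$$
where the constant $\ell>0$ is chosen in the next paragraph.

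Take $N$ with $C_3\le e^{Ns\sigma/4}$. If $|J_i|<\ell$ and $J_i$ is not tame, then
$|T'(x_i)|\le\ell/\eta+M\ell$, so that $x_i$ is close to $\Cr$. By \eqref{5,,1} the sets
$T(\Cr),\dots,T^N(\Cr)$ do not meet $\Cr$. Hence we can fix $\ell$ so that, for all small $h$, any two
such indices differ by more than $N$. Then on $G_k$ at most $2+j/N$ of the intervals
$J_0,\dots,J_{j-1}$ are not tame, and
\begin{equation}\label{7,,6}
 \prod_{i<j}\kappa_i\le C_3^2\,e^{js\sigma/2},\qquad j\le k .
\end{equation}

Now let $j<k$ be an index at which $\gamma(x_i)$ is least. Apply Theorem \ref{6..1} to
$x_0,\dots,x_j$ and to $x_j,\dots,x_{k-1}$. In both cases the factor $\gamma(x_j)$ cancels. As
$\gmax(K_i)\ge\gamma(x_i)$, we get
\begin{equation}\label{7,,7}
 \prod_{i<j}\gmax(K_i)\ge c_0e^{\sigma j},\qquad \prod_{j<i<k}\gmax(K_i)\ge c_0e^{\sigma(k-j)} .
\end{equation}
For the one remaining factor we use $\gmax(K_j)\ge|K_j|/C_1$. Put $\theta=e^{-s\sigma/4}$, and let $C$
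denote constants independent of $n$, $k$, $J$ and the outcome. On $G_k$, relations
\eqref{7,,5}--\eqref{7,,7} give
$$
 |K_j|^{-s}\le C|J|^{-s}\,W'_j\,\theta^{2j},\qquad
 |J_k|^{-s}\le C|J|^{-s}\,W_k\,\theta^{2k}\,|K_j|^{-s}.
$$
Substitute the first inequality into the second and take the square root. Since $j$ depends on the
outcome, we sum over all its values:
$$
 |J_k|^{-q}\,\mathbf 1_{G_k}\le C|J|^{-2q}\,\theta^k\sum_{j<k}\theta^j\sqrt{W_kW'_j}\,.
$$
By the Cauchy--Schwarz inequality each square root has mean at most $\sqrt{C_2}$. Therefore
\begin{equation}\label{7,,8}
 \Ex\bigl[\,|J_k|^{-q}\,\mathbf 1_{G_k}\bigr]\le C\theta^k|J|^{-2q}.
\end{equation}

Outside $G_k$ there is a last index $i\in\{1,\dots,k-1\}$ with $|J_i|\ge\ell$. For each fixed $i$ we
condition on $J_i$ and apply \eqref{7,,8} to the chain started at $J_i$. Summing over $i$, we obtain
$$
 \Ex\,|J_k|^{-q}\le C\theta^k|J|^{-2q}+C\ell^{-2q}\sum_{i=1}^{k-1}\theta^{k-i}.
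$$
This proves \eqref{7,,1} for $k\ge1$. For $k=0$ it is obvious. \qed

\section{The proof of the convergence theorem}\label{8..}

We now prove Theorem \ref{5..2}. Fix $q\in(0,1/2)$. Denote by $\mathcal K_R$ the set of densities $g$
on $[0,1]$, extended by zero to $\mathbb R$, such that
$$
 \int_{\mathbb R}|g(x+t)-g(x)|\,dx\le R|t|^q\qquad\text{for all}\ \ t .
$$
This set is convex and closed, and by the Kolmogorov--Riesz criterion it is compact in $L^1$. For
$g\in\mathcal K_R$ we have
\begin{equation}\label{8,,1}
 \norm{g-E_ng}\le\frac1h\int_{-h}^h\int_{\mathbb R}|g(x+t)-g(x)|\,dx\,dt\le2Rn^{-q}.
\end{equation}
The density $u_J$ belongs to $\mathcal K_R$ with $R=2|J|^{-q}$. So for $n\ge n_0$ Theorem \ref{7..1}
gives
\begin{equation}\label{8,,2}
 Q_n^ku_J\in\mathcal K_R,\qquad R=2C_*\bigl(1+\theta^k|J|^{-2q}\bigr).
\end{equation}
Put $\mathcal K=\mathcal K_{4C_*}$ and $k_n=\lceil\ln n/\ln(1/\theta)\rceil$. A step density is a
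convex combination of the $u_I$ with $|I|=1/n$. Hence
\begin{equation}\label{8,,3}
 Q_n^{k_n}g\in\mathcal K\qquad\text{for every step density}\ \ g .
\end{equation}

a) By \eqref{8,,3} every Ulam density $f_n$ with $n\ge n_0$ lies in the compact set $\mathcal K$. The
operators $E_n$ tend strongly to the identity. So for each fixed $i$ we have $Q_n^i\to P^i$ strongly,
and therefore uniformly on compact sets. Passing to the limit in $f_n=Q_nf_n$, we see that every limit
point of the sequence $f_n$ is an invariant density belonging to $\mathcal K$.

b) By a), the unique invariant density $f$ lies in $\mathcal K$. So \eqref{8,,1} gives
$\norm{f-E_nf}=O(n^{-q})$. The left inequality in \eqref{5,,3} is Proposition \ref{2..1}\,c). It
remains to prove uniqueness and the right inequality.

Letting $n\to\infty$ in \eqref{8,,2}, we see that for a fixed interval $J$ all the densities $P^ku_J$
lie in one set $\mathcal K_R$. So do their averages $N^{-1}\sum_{i<N}P^iu_J$. Every limit point of
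these averages is an invariant density, and thus they converge to $f$. The functions $u_J$ span a
dense subspace of $L^1$. It follows that $N^{-1}\sum_{i<N}P^ig\to f$ for every density $g$, uniformly
on $\mathcal K$. Fix $N$ such that these averages are within $1/8$ of $f$ for all $g\in\mathcal K$.

For large $n$ we also have $\norm{Q_n^ig-P^ig}\le1/8$ for all $i<N$ and $g\in\mathcal K$. In view of
\eqref{8,,3}, the operator
$$
 V_n=\frac1N\sum_{i=0}^{N-1}Q_n^{k_n+i}
$$
then satisfies $\norm{V_ng-f}\le1/4$ for every step density $g$. The difference of two step densities
$g,g'$ can be written as $\frac12\norm{g-g'}(g_+-g_-)$, where $g_\pm$ are again step densities. Hence
\begin{equation}\label{8,,4}
 \norm{V_ng-V_ng'}\le\frac14\norm{g-g'}.
\end{equation}
Ulam densities are fixed by $V_n$, so there is only one of them.

Finally, take $g=E_nf$. Since $Pf=f$, we have $Q_ng-g=Q_n(E_nf-f)$. Consequently
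$\norm{V_ng-g}\le(k_n+N)\norm{f-E_nf}$. By \eqref{8,,4},
$$
 \norm{f_n-g}\le\norm{V_nf_n-V_ng}+\norm{V_ng-g}\le\frac14\norm{f_n-g}+(k_n+N)\norm{f-E_nf}.
$$
Therefore
$$
 \norm{f_n-f}\le\Bigl(1+\frac43(k_n+N)\Bigr)\norm{f-E_nf}.
$$
As $k_n=O(\ln n)$, this proves \eqref{5,,3}. \qed

\end{document}
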